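\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}\newcommand{\cV}{\mathcal V}\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}\newcommand{\cW}{\mathcal W}\newcommand{\cR}{\mathcal R}
\newcommand{\FF}{\mathbb F}\newcommand{\ZZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}
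\newcommand{\HH}{\mathbb H}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\tor}{\mathrm{tor}}
\newcommand{\can}{\mathrm{can}}\newcommand{\sub}{\mathrm{sub}}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Unramifiedness and torsion in coherent cohomology]{Unramifiedness and torsion in the coherent cohomology of Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field. For $p$ unramified in $F$, we attach Galois pseudo-representations to the mod $p^m$ coherent cohomology of Hilbert modular varieties in every degree and every weight, with no parity condition. If $p$ is odd and the weight is one at a prime $\fp\mid p$, we prove that they are unramified at $\fp$, with no hypothesis on the residual representation. For every $p$, however ramified in $F$, we prove the same for mod $p$ eigenclasses of any degree whose Hecke polynomial at $\fp$ has distinct roots.
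\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The modularity lifting method of F. Calegari and D. Geraghty (\cite{CG}) asks two things of torsion cohomology classes: they should have Galois representations, and these should have the predicted local behavior. For the coherent cohomology of Hilbert modular varieties, existence was proved by M. Emerton, D. Reduzzi and L. Xiao (\cite{ERX}) when the weight is paritious and $p$ is unramified. Ramified primes were treated in \cite{RX}, and more general Shimura varieties in \cite{Box} and \cite{GK}. F. Diamond and S. Sasaki (\cite{DS1}, \cite{DS2}) removed the parity condition for mod $p$ eigenforms, that is, in degree zero.

The basic local property was singled out in the introduction of \cite{ERX}: a class whose weight is $1$ at all embeddings above a prime $\fp\mid p$ should be unramified at $\fp$. In degree zero there are results of Dimitrov--Wiese (\cite{DW}) and Deo--Dimitrov--Wiese (\cite{DDW}) in parallel weight one, and of De Maria (\cite{DM}) and Kansal--Levin--Savitt (\cite{KLS}, Theorem 1.3) when the weights away from $\fp$ may vary. For the intermediate degrees, \cite{ERX2} treats real quadratic fields with $p>3$ inert, when the residual representation has large image and distinct Frobenius eigenvalues.

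Here we consider both questions in all degrees, for a totally real field $F$ of any degree $g>1$. Let $\cO$ be the ring of integers of a large enough finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $\FF$. Put $R_m=\cO/\varpi^m$, and let $\Sigma$ be the set of $p$-adic embeddings of $F$. Let $X^\tor$ be a smooth toroidal compactification, with boundary $\mathtt D$, of the Hilbert modular Shimura variety of level $K$ prime to $p$. Any pair $\kappa=(k,l)\in\ZZ^\Sigma\times\ZZ^\Sigma$ defines a line bundle $\omega^\kappa=\bigotimes_\tau\omega_\tau^{k_\tau}\otimes\epsilon_\tau^{l_\tau}$ on $X^\tor_{R_m}$, once $K$ is small enough. The paritious weights of \cite{ERX} are those for which $k_\tau+2l_\tau$ is independent of $\tau$. We say that $\kappa$ is \emph{one at} $\fp$ if $(k_\tau,l_\tau)=(1,0)$ for all $\tau$ above $\fp$. Let $\mathtt S$ consist of the places dividing $p\infty$ and those where $K$ is not maximal. For arbitrary $i\geq0$, $m\geq 1$ and $\kappa$, let $H$ be either of the modules
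\[
H^i(X^\tor_{R_m},\omega^\kappa(-\mathtt D)),\qquad H^i(X^\tor_{R_m},\omega^\kappa).
\]
Let $\TT(H)\subset\operatorname{End}(H)$ be the $\cO$-algebra generated by the Hecke operators $T_\fq,S_\fq$ with $\fq\notin\mathtt S$. Pseudo-representations are determinants in the sense of \cite{Che}.

\begin{maintheorem}\label{A}
If $p$ is unramified in $F$, there is a continuous two-dimensional pseudo-representation of $G_{F,\mathtt S}$ with values in $\TT(H)$ such that $\Frob_\fq$ has characteristic polynomial $x^2-T_\fq x+S_\fq$ for all $\fq\notin\mathtt S$. For arbitrary $p$ and $m=1$, every eigenclass $c\in H$ has a semisimple representation $\bar\rho_c:G_{F,\mathtt S}\to GL_2(\overline\FF)$ with the corresponding property.
\end{maintheorem}

\begin{maintheorem}\label{B}
Suppose that $p$ is odd and unramified in $F$, and that $\kappa$ is one at $\fp$. Then the pseudo-representation of Theorem \ref{A} is unramified at $\fp$, and $\Frob_\fp$ has characteristic polynomial $x^2-T_\fp x+S_\fp$. In particular $T_\fp\in\TT(H)$.
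\end{maintheorem}

\begin{maintheorem}\label{C}
Let $p$ be any prime, possibly $2$ and possibly ramified in $F$. Suppose that $m=1$ and that $\kappa$ is one at $\fp$. Let $c\in H$ be an eigenclass with $T_\fp c=a c$ and $S_\fp c=s c$. Then inertia at $\fp$ acts unipotently in $\bar\rho_c$. If $a^2\neq4s$, then $\bar\rho_c$ is unramified at $\fp$, and $\Frob_\fp$ has characteristic polynomial $x^2-ax+s$.
\end{maintheorem}

Theorem \ref{B} confirms the expectation of \cite{ERX} for all odd $p$. It involves no nilpotent ideal and it includes the Eisenstein components of $\TT(H)$. No patching is used. One expects its conclusion also for $p=2$ and for ramified $p$. We do not prove this: for those primes we have only Theorem \ref{C}.

Let us describe the proof of Theorem \ref{B} when $p$ is inert. Diamond's trace map (\cite{D2}) defines an operator $U$ on the cohomology of $\omega\otimes\cF$, where $\omega$ is the line bundle of parallel weight one and $\cF$ is any bundle depending functorially on the universal abelian scheme $A$. We take for $\cF$ certain bundles $\cF_0,\cF_1,\dots$ built from the algebra of functions on $A[p]$. Two copies of $H$ embed in the $U$-ordinary cohomology of $\cF_0$. By the doubling argument of \cite{Wie}, \cite{CG} and \cite{CS}, it is enough to show that this ordinary cohomology is also ordinary on the Galois side. Modulo $p$, each $\cF_n$ is filtered by pieces of regular weight, and each piece has ordinary cohomology in a single degree. This alone would give the result only up to nilpotents. The main point is that a lattice lying in both $\cF_n$ and a rescaling of $\cF_{n+1}$ exhibits the ordinary part of $H^i$ for $\cF_n/\varpi^m$ as a \emph{subquotient} of that for $\cF_{n+1}/\varpi^m$. For suitable large $n$, the latter is controlled by ordinary forms of regular weight in characteristic zero.

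Several of the ideas have precedents. The lattices just mentioned imitate the Mazur--Nygaard filtration (\cite{BO}, \S8). The vanishing theorem in regular weights belongs to higher Hida theory (see \cite{BP}, and \cite{Gro} for totally split $p$), and its proof uses the combinatorics of the Goren--Oort cycles of \cite{TX}. At the primes other than $\fp$ we use the weight shifting operators of \cite{ERX}, organized in a Cousin complex as in \cite{BCGP}. As in \cite{DS1}, parity is changed by adding level at $p$.

Section 2 sets up the cohomology groups and the operator $U$. Section 3 compares different coefficient bundles. Section 4 proves the vanishing theorem and deduces Theorems \ref{A}, \ref{B} and \ref{C}.

\section{Hilbert modular schemes and Hecke operators}

\subsection{Splitting models}\label{models}
We recall some facts from \cite{RX}, \cite{D1} and \cite{D3}. The set $\Sigma_\fp$ of embeddings above a prime $\fp\mid p$ falls into $f_\fp$ blocks of $e_\fp$ elements, according to the induced embedding of $\cO_F/\fp$. We order each block, and arrange the blocks cyclically following Frobenius. Write $\tau\pm1$ for the neighbors of $\tau$ in the resulting cycle. Put $n_\tau=p$ if $\tau$ is first in its block, and $n_\tau=1$ otherwise.

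Let $X$ be the Pappas--Rapoport model of the Shimura variety, which is smooth over $\cO$. It is a quotient of a moduli space of abelian schemes $A$ with real multiplication and with a filtration on $\omega_A$, whose graded pieces are line bundles $\omega_\tau$. Let $j:X\to X^*$ be the minimal compactification and $\nu:X^\tor\to X^*$ the projection. There are subquotients $\cH_\tau$ of $H^1_{\mathrm{dR}}(A)$ of rank two, and exact sequences
\begin{equation}\label{hodge}
0\to\omega_\tau\to\cH_\tau\to\eta_\tau\to0,\qquad
0\to\eta_{\tau-1}^{n_\tau}\to\cH_\tau\to\omega_{\tau-1}^{n_\tau}\to0,
\end{equation}
the second one over $\FF$ only. Both are functorial for isogenies respecting the filtrations. Put $\epsilon_\tau=\omega_\tau\otimes\eta_\tau$ and $\omega=\bigotimes_\tau\omega_\tau$. By \eqref{hodge}, a power of $\epsilon_\tau$ is canonically trivial over $\FF$. The sheaf $\Omega^1_X$ has a filtration with graded pieces $\omega_\tau^2\otimes\epsilon_\tau^{-1}$.

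The composite $h_\tau:\omega_\tau\to\omega_{\tau-1}^{n_\tau}$ is the partial Hasse invariant. It has the same divisor $Z_\tau$ as the composite $\eta_{\tau-1}^{n_\tau}\to\eta_\tau$. The $Z_\tau$ are smooth, proper and non-empty (\cite{DK}), and have normal crossings. Being Hecke stable, they meet every component of $X_\FF$. On $Z_\tau$ we get an isomorphism $b_\tau:\omega_\tau\simeq\eta_{\tau-1}^{n_\tau}$. As in \cite{ERX}, 3.3, high $p$-power powers of such sections lift canonically to nilpotent thickenings.

Let $c_\tau$ be a large constant plus the position of $\tau$ in its block, so that $n_\tau c_\tau>c_{\tau-1}$. A power $\cL$ of $\bigotimes_\tau(\omega_\tau^2\otimes\epsilon_\tau^{-1})^{c_\tau}$ descends to an ample line bundle on $X^*_\FF$. Indeed $\omega$ is ample on the minimal compactification of the Deligne--Pappas model, and increasing weights are relatively ample on flag varieties. We replace $\cL$ by a power whenever convenient.

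Now fix $\fp\mid p$ and a uniformizer $\varpi_\fp$. Put $d=|\Sigma_\fp|$, $q=|\cO_F/\fp|$ and $\Sigma'=\Sigma-\Sigma_\fp$, and factor $\cL=\cL_\fp\otimes\cL'$ accordingly. For $I\subset\Sigma'$ let $Z_I=\bigcap_{\tau\in I}Z_\tau$, and let $Z_I^\circ$ be the open subset where $h_\tau\neq0$ for all $\tau\in\Sigma'-I$. The weights of these $h_\tau$ and of the $b_\tau$ with $\tau\in I$ form a basis of $\mathbb Q^{\Sigma'}$. Hence there are Hecke-equivariant isomorphisms
\begin{equation}\label{period}
\cL'|_{Z_I}\simeq\cO_{Z_I}\Big(\sum\nolimits_{\tau\in\Sigma'-I}u_\tau Z_\tau\Big),\qquad u_\tau\in\ZZ .
\end{equation}
If $p$ is unramified then $u_\tau\geq0$. Indeed, up to a positive factor the coordinates solve a cyclic system $pu_{\tau+1}=1\pm u_\tau$, and the maps $u\mapsto(1\pm u)/p$ are contractions of $[0,1]$.

Let $\pi_1,\pi_2:Y\to X$ be the model with Iwahori level at $\fp$. It classifies isogenies $A\to A'=A/C$ with $C\subset A[\fp]$ of order $q$, and $\pi_1,\pi_2$ give $A$ and $A'$. Pullback gives maps $\alpha_\tau:\pi_2^*\omega_\tau\to\pi_1^*\omega_\tau$ and $\beta_\tau:\pi_2^*\eta_\tau\to\pi_1^*\eta_\tau$. We use the following facts from \cite{D2} and \cite{D3}.
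\begin{itemize}
\item Locally, $Y$ is smooth over $\cO[\alpha_\tau,\beta_\tau]_{\tau\in\Sigma_\fp}/(\alpha_\tau\beta_\tau-\tau(\varpi_\fp))$. Thus $Y_\FF$ is reduced, and at each of its generic points exactly one of $\alpha_\tau,\beta_\tau$ vanishes. By the Serre--Tate theorem, the $h_\tau$ with $\tau\in\Sigma'$ form a regular sequence on $Y_\FF$.
\item The $\pi_i$ extend to proper maps $Y^*\to X^*$, finite near the cusps.
\item $R\pi_{1*}\pi_2^*\omega$ is a vector bundle in degree $0$. There is a map $\tr:\pi_{1*}\pi_2^*\omega\to\omega$, the \emph{saving trace}, which in characteristic zero is $q^{-1}$ times pullback followed by the usual trace.
\end{itemize}

\subsection{Hecke bundles and their cohomology}
Along a geometric cusp, $X^\tor$ is formally $\mathfrak T/\Gamma$. Here $\mathfrak T$ is a formal torus embedding with monomials $z^\xi$, for $\xi$ in a lattice $\Lambda\subset F$, and $\Gamma$ is a group of units. A vector bundle on $X$ is \emph{graded} if its pullback to the Tate charts is given $\Gamma$-equivariantly in the form $\bigoplus_{\xi\in F/\Lambda}V_\xi\otimes z^\xi\cO$, with $\bigoplus V_\xi$ finite free over the coefficient ring. The bundles of \ref{models} are graded. So is the function algebra $\cO(A[\mathfrak n])$, since $A[\mathfrak n]$ is a disjoint union of Kummer torsors of monomials.

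\begin{definition}
A \emph{Hecke bundle} over $\cO$ or $R_m$ is a graded vector bundle $\cF$, equivariant for prime-to-$p$ quasi-isogenies, with a compatible map $\phi:\pi_2^*\cF\to\pi_1^*\cF$. Morphisms respect all these structures. A Hecke bundle over $R_m$ is \emph{neutral} if it is a quotient of two Hecke sub-bundles of $\cB\otimes R_m$, where $\cB$ is a tensor product of copies of $\cO(A[\mathfrak n])$ and of its dual, for some $\mathfrak n\mid p^\infty$ prime to $\fp$.
\end{definition}

All our examples are functorial in $A$, and $\phi$ is pullback by the universal isogeny. They descend to $X$ when the units in $K$ act trivially on them, and we only consider levels at which they do. Over $R_m$, the bundle $\omega_A$ is the cotangent space of $A[p^m]$, and $H^1(A,\cO_A)=\Hom(A[p^m],\mathbb G_a)$. Hence $\omega_\tau^{\pm1}$ and $\eta_\tau^{\pm1}$ are neutral for $\tau\in\Sigma'$.

A \emph{stratum} is the zero scheme $Z\subset X_{R_m}$ of canonical lifts of powers of the $h_\tau$, for $\tau$ in some $I\subset\Sigma'$. It has a Koszul resolution by neutral line bundles. A \emph{Hecke sheaf} is a filtered colimit of sheaves $\cF\otimes\cO_Z$, where $\cF$ is a Hecke bundle and $Z$ is a stratum. Tensoring the complexes $[\cO[1/h_\tau]\to\cO[1/h_\tau]/\cO]$ over $\tau\in\Sigma'$ gives the \emph{Cousin resolution}
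\[
\cO_{X_{R_m}}\to\cC^\bullet,\qquad \cC^k=\bigoplus\nolimits_{|I|=k}\cC_I .
\]
Each $\cC_I$ is flat over $R_m$, and is a union of neutral twists of sheaves $\cO_Z$ with $Z$ a thickening of $Z_I$.

A graded bundle has extensions $\cF^\can\supset\cF^\sub=\cF^\can(-\mathtt D)$ to $X^\tor$, where $\cF^\can$ is spanned on the chart of a cone by the terms with $\xi\geq0$ on that cone. Both extensions are exact in $\cF$.

\begin{lemma}\label{cusp}
We have $\nu_*\cF^\can=j_*\cF$, and its quotient by $\nu_*\cF^\sub$ has stalk $V_0^\Gamma$ at a cusp. For $i>0$ we have $R^i\nu_*\cF^\sub=0$, while $R^i\nu_*\cF^\can$ has stalk $H^i(\Gamma,V_0)$.
\end{lemma}

\begin{proof}
The usual computation (\cite{Lan}, \S8) is unaffected by fractional exponents. The cohomology of $\mathfrak T$ is computed one exponent at a time. The part of the positive cone where the linear form $\xi$ is negative (resp.\ non-positive) is convex. So $\xi$ contributes only in degree $0$, and only if that part is empty. Thus $R\Gamma(\mathfrak T,\cF^\sub)=\prod_{\xi\gg0}V_\xi z^\xi$, and for $\cF^\can$ one adds $V_0$. The product is a coinduced $\Gamma$-module. Now take $\Gamma$-cohomology and apply the theorem on formal functions. The equality with $j_*\cF$ is K\"ocher's principle.
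\end{proof}

We build the twist by $\omega$ into the notation, setting
\[
H^i(\cF)=H^i(X^\tor,(\omega\otimes\cF)^\can),\qquad H^i_c(\cF)=H^i(X^\tor,(\omega\otimes\cF)^\sub).
\]
The same notation applies to Hecke sheaves and to bounded below complexes of them.

We remove the groups $H^i(\Gamma,V_0)$ by an auxiliary tower. Choose a set $Q$ of primes outside $\mathtt S$ with two properties: every subgroup of finite index in $\cO_F^\times$ contains the units congruent to $1$ modulo some ideal supported on $Q$; and the Frobenius elements at primes outside $\mathtt S\cup Q$ are dense in $G_F$. Such a set exists, because in Chevalley's theorem (\cite{Chv}) the ideal can avoid any given finite set of primes: one alternately chooses finitely many primes to put in $Q$ and to keep out of it. Let $X_\infty\to X$ be the pro-\'etale Galois cover obtained by shrinking $K$ at $Q$, and let $\cO_\infty$ be its algebra. From now on all levels lie in this tower, and equivariance is only required away from $Q$. Then $\cO_\infty$ is a Hecke sheaf. Put
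\[
\HH^i(\cF)=H^i(\cF\otimes\cO_\infty),
\]
the colimit of $H^i(\cF)$ along the tower. Over $R_m$, the higher cohomology of $\Gamma$ dies in this colimit. By Lemma \ref{cusp}, $\HH^i(\cF)$ is therefore the cohomology on $X^*$ of $j_*(\omega\otimes\cF\otimes\cO_\infty)$, and
\begin{equation}\label{fromc}
\text{for $i>0$, every class in $\HH^i(\cF)$ comes from $H^i_c(\cF)$ at some level.}
\end{equation}
The Amitsur complex $\cF\otimes\cO_\infty^{\otimes(\bullet+1)}$ resolves $\cF$, and its terms are sums of copies of $\cF\otimes\cO_\infty$. Consequently
\begin{equation}\label{amitsur}
H^i(\cF)=H^i\big(X^*,j_*(\omega\otimes\cF\otimes\cO_\infty^{\otimes(\bullet+1)})\big).
\end{equation}

\subsection{Hecke operators}\label{ops}
For $\fq\notin\mathtt S$, the operator $T_\fq$ is $(\mathrm N\fq)^{-1}$ times the sum of the pullbacks along the $\mathrm N\fq+1$ isogenies of degree $\mathrm N\fq$ with kernel in $A[\fq]$. The operator $S_\fq$ is $(\mathrm N\fq)^{-1}$ times the pullback along $A\to A/A[\fq]$. For a Hecke sheaf $\cF$ consider the composite
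\[
H^i(X^*,j_*(\omega\otimes\cF))\xrightarrow{\phi\circ\pi_2^*}H^i(Y^*,j_*(\pi_2^*\omega\otimes\pi_1^*\cF))
=H^i(X^*,j_*(\pi_{1*}\pi_2^*\omega\otimes\cF))\xrightarrow{\tr}H^i(X^*,j_*(\omega\otimes\cF)).
\]
The equality holds because strata are Tor-independent of $\pi_1$. This construction is natural for complexes, so by \eqref{amitsur} it defines an operator $U$ on $H^i(\cF)$. Restricting it to sections without constant term defines $U$ on $H^i_c(\cF)$. Over $\cO$ we pass to the limit over $m$. All these groups are modules over
\[
\TT=\cO[\,T_\fq,S_\fq:\fq\notin\mathtt S\cup Q\,][U],
\]
and long exact sequences are $\TT$-linear. The action of $U$ is locally finite, so the ordinary part $(\cdot)^\ord$ is defined and exact.

If $\kappa$ is one at $\fp$, then $\omega^\kappa=\omega\otimes\cV$ for a neutral line bundle $\cV$. We write $T_\fp$ for the operator $U$ on $H^i(\cV)=H^i(X^\tor,\omega^\kappa)$. The automorphism $S_\fp$ is defined like $S_\fq$; it is integral because pullback along $A\to A/A[\fp]$ is $q$ times an isomorphism on $\omega$.

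The bundle $\bigotimes_\tau\epsilon_\tau$ is trivial, with isogenies acting by their degree. So Serre duality identifies $H^i(X^\tor_{R_m},\omega^\kappa(-\mathtt D))$ with the dual of $H^{g-i}(X^\tor_{R_m},\omega^{(2-k,-l)})$, and the transposes of $T_\fq,S_\fq$ are $S_\fq^{-1}T_\fq,S_\fq^{-1}$. We let $T_\fp,S_\fp$ act on the cuspidal groups by the same rule. If $(k,l)$ is one at $\fp$, so is $(2-k,-l)$. Dualizing pseudo-representations, \emph{it suffices to prove the theorems for $H=H^i(X^\tor_{R_m},\omega^\kappa)$.}

\section{Weight shifting}

\subsection{Equivalences}
A morphism $f:\cF\to\cF'$ of Hecke bundles is an \emph{equivalence} if, after tensoring with any Hecke sheaf, it induces isomorphisms on the ordinary parts of $H^\bullet$ and $H_c^\bullet$. A Hecke bundle is \emph{null} if $\phi\equiv0\bmod\varpi$. Its tensor product with any Hecke sheaf then has no ordinary cohomology. For example, $\omega_\tau\otimes\eta_\tau$ is null for $\tau\in\Sigma_\fp$.

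\begin{lemma}\label{equiv}
The morphism $f$ is an equivalence in each of the following cases.
\begin{enumerate}
\item There is a graded map $\psi:\pi_2^*\cF'\to\pi_1^*\cF$ with $\psi\circ\pi_2^*f=\phi_\cF$ and $\pi_1^*f\circ\psi=\phi_{\cF'}$.
\item $f$ is surjective or is the inclusion of a sub-bundle, and $\phi_\cF$, $\phi_{\cF'}$ have the same rank at each generic point of $Y_\FF$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\psi$ induces a map on cohomology whose composites with $f$ in either order are $U$. In (2), the ranks show that $\phi$ vanishes on the kernel or cokernel of $f$ at the generic points. Since $Y_\FF$ is reduced, that kernel or cokernel is null.
\end{proof}

\subsection{Monomials}
For $J\subset\Sigma_\fp$ and $\ba\in\ZZ_{\geq0}^{\Sigma_\fp}$ define the \emph{monomial}
\[
\lambda_J^\ba=\bigotimes\nolimits_{\tau\in\Sigma_\fp-J}\omega_\tau^{a_\tau}\otimes\bigotimes\nolimits_{\tau\in J}\eta_\tau^{a_\tau}.
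\]
Call it \emph{regular} if all $a_\tau\geq1$ and $\ba\neq\one=(1,\dots,1)$. Let $L$ be the lattice spanned by the vectors $n_\tau\be_{\tau-1}-\be_\tau$, where $(\be_\tau)$ is the standard basis. Then $\ZZ^{\Sigma_\fp}/L$ is cyclic of order $q-1$, generated by any $\be_\tau$. Moreover $N\one\in L$ if and only if $(p-1)\mid Ne_\fp$. In this paragraph we work over $\FF$.

\begin{lemma}\label{move}
\begin{enumerate}
\item If $a_\tau\geq2$, then $\lambda_J^\ba$ is equivalent to an extension of $\lambda_J^{\ba-\be_\tau}\otimes\omega_{\tau-1}^{n_\tau}$ by $\lambda_J^{\ba-\be_\tau}\otimes\eta_{\tau-1}^{n_\tau}$. If also $a_{\tau-1}\geq1$, it is equivalent to $\lambda_J^{\ba-\be_\tau+n_\tau\be_{\tau-1}}$.
\item Regular monomials $\lambda_J^\ba$, $\lambda_J^{\ba'}$ with $\ba-\ba'\in L$ are linked by a chain of equivalences.
\end{enumerate}
\end{lemma}

\begin{proof}
Tensor the sequences \eqref{hodge} with $\lambda_J^{\ba-\be_\tau}$. In the first, one outer term is $\lambda_J^\ba$ and the other is null. In the second, one outer term is null if $a_{\tau-1}\geq1$. This proves (1). By (1), any regular exponent can be brought to the form $\one+a\be_{\tau_0}$ with $a\geq1$ and $\tau_0$ fixed. Moving one factor once around the cycle replaces $a$ by $a+q-1$. This proves (2).
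\end{proof}

The next lemma is needed only for ramified primes. Similar degree computations occur in \cite{DK}.

\begin{lemma}\label{bwb}
Suppose that $e_\fp\geq2$, $a_\tau=1$ and $a_{\tau-1}=0$, and let $\cV$ be a neutral line bundle. The $\TT$-modules $H^i(\lambda_J^\ba\otimes\cV)$ do not change if the factor $\omega_\tau$ is replaced by $\omega_{\tau-1}^{n_\tau}$, or the factor $\eta_\tau$ by $\eta_{\tau-1}^{n_\tau}$.
\end{lemma}

\begin{proof}
The two bundles are related by an injective morphism with divisor $Z_\tau$. We claim that there is a proper map $Z_\tau\to Z'$ whose reduced geometric fibers are projective lines with trivial normal bundle in $Z_\tau$. We claim also that on these lines $\omega_{\tau-1}$ has degree $-1$, $\omega_\tau$ has degree $n_\tau$, and the other $\omega_{\tau'}$ have degree $0$. Granting this, the cokernel twisted by $\omega$ has degree $-1$ on the lines in both cases. By the theorem on formal functions it has no cohomology, which proves the lemma.

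If $n_\tau=1$, then $Z_\tau$ is the locus where $\varpi_\fp$ kills the rank two subquotient of $\omega_A$ with graded pieces $\omega_{\tau-1},\omega_\tau$. The line $\omega_{\tau-1}$ in it is then arbitrary, and forgetting this line gives the required $\mathbb P^1$-bundle.

If $n_\tau=p$, then $n_{\tau+1}=1$. We use the partial Frobenius $\Phi$ of $X_\FF$ (\cite{D1}). It is a factor of the Frobenius morphism, maps $Z_\tau$ homeomorphically to $Z_{\tau+1}$, and pulls $\omega_{\tau'}$ back to $\omega_{\tau'-1}^{n_{\tau'}}$ for $\tau'\in\Sigma_\fp$ and to $\omega_{\tau'}$ for $\tau'\in\Sigma'$. Compose $\Phi$ with the $\mathbb P^1$-bundle on $Z_{\tau+1}$, and let $B$ be the normalization of a reduced fiber. The map $B\to\mathbb P^1$ is purely inseparable of degree $r\leq p$, so $B\simeq\mathbb P^1$. Since $\omega_{\tau-1}^p$ has degree $-r$ on $B$, we get $r=p$ and the stated degrees.

The graded pieces of $\Omega^1_X|_B$ now have degrees $-2,2p,0,\dots,0$. The map $\Omega^1_X|_B\to\Omega^1_B$ is non-zero, and the first graded piece on which it does not vanish must be the one of degree $-2$. So it is surjective, and the injective map $B\to X$ is a closed immersion. The conormal bundle of $B$ in $X_\FF$ is globally generated of degree $2p$. The conormal bundle in $Z_\tau$ is its quotient by $\cO(-Z_\tau)|_B$, which has degree $2p$. It is thus globally generated of degree $0$, hence trivial.
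\end{proof}

\subsection{Bundles attached to $A[\fp]$}
Call $\tau\in\Sigma_\fp$ \emph{final} if it is last in its block. If $e_\fp=1$, every $\tau$ is final. The augmentation ideal of $\cO(A[\fp])$ decomposes under $(\cO_F/\fp)^\times$. Let $\cE_0$ be the invariant part, and for $\tau$ final let $\cE_\tau$ be the part belonging to the Teichm\"uller lift of $\tau$. Define Hecke bundles over $\cO$ by
\[
\cF_n=\bigotimes\nolimits_{\tau\text{ final}}\cE_\tau^{\otimes(n+1)(p-1)}\qquad(n\geq0).
\]

\begin{lemma}\label{E}
\begin{enumerate}
\item On $\cE_\tau$ the map $\phi$ has constant rank one. Multiplication $\cF_0\to\cE_0$ is an equivalence.
\item Over $\FF$ there are a sub-bundle $\eta_\tau\subset\cE_\tau$ and a surjection $\cE_\tau\to\omega_\tau$, with composite zero.
\item If $e_\fp=1$, the surjection lifts to $\cE_\tau\to\omega_\tau/p$. If $\cE'_\tau$ is its kernel, multiplication $\cE_{\tau-1}^{\otimes p}\to\cE'_\tau$ is an equivalence.
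\end{enumerate}
\end{lemma}

\begin{proof}
The map $A[\fp]\to A'[\fp]$ is a faithfully flat map onto $C'=A[\fp]/C$, followed by a closed immersion. Since $Y$ is flat over $\cO$, Raynaud's classification (\cite{Ray}, \S1.4) applies to $C$ and $C'$. The isotypic parts $\cR_\tau,\cR_0$ of the augmentation ideal of $C'$ are line bundles. Locally $\cO(C')$ is generated by bases $x_\tau$ of the $\cR_\tau$, subject to $x_{\tau^-}^p=v_\tau x_\tau$, where $\tau^-$ is the preceding final embedding and $v_\tau$ divides $p$. In particular $\bigotimes\cR_\tau^{p-1}\simeq\cR_0$. Thus $\phi$ is a surjection onto $\cR_\tau$ or $\cR_0$ followed by the inclusion of a sub-bundle, and (1) follows from Lemma \ref{equiv}(1).

The cotangent space of $A[\fp]$ is $\omega_A/\fp\omega_A$, which over $\FF$ surjects onto $\omega_\tau$ for $\tau$ final. The additive functions on $A[\fp]$ form the kernel of $\varpi_\fp$ on the $\fp$-part of $H^1(A,\cO_A)$, which contains $\eta_\tau$. This holds after any base change, so $\eta_\tau$ is a sub-bundle of $\cE_\tau$. On the dense ordinary locus, additive functions factor through the \'etale quotient, so the composite vanishes. This proves (2).

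If $e_\fp=1$, the cotangent space is $\bigoplus\omega_\tau/p$, and $\cE'_\tau$ is the $\tau$-part of the square of the augmentation ideal. The image of $\pi_2^*\cE'_\tau$ in $\cR_\tau$ is therefore $v_\tau\cR_\tau\simeq\cR_{\tau-1}^{p}$. Composing with $\cR_{\tau-1}^p\subset\pi_1^*\cE_{\tau-1}^{\otimes p}$ gives a map $\psi$ as in Lemma \ref{equiv}(1).
\end{proof}

Single out one factor $\cE_\tau$ of $\cF_n/\varpi$ for each final $\tau$, and filter it by $\ker(\cE_\tau\to\omega_\tau)$. In the product filtration, the graded piece of index $t$ is $\bigoplus_{|J|=t}\cQ_J$, where $\cQ_J$ involves the kernel for $\tau\in J$ and $\omega_\tau$ for $\tau\notin J$. At a generic point, $\phi$ has rank $0$ on the kernel if $\alpha_\tau\neq0$, and rank $1$ if $\beta_\tau\neq0$. Applying Lemma \ref{equiv}(2) to the maps of Lemma \ref{E}(2), one factor at a time, we obtain:
\begin{equation}\label{QJ}
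\cQ_J\ \text{ is equivalent to }\ \lambda_J^{\ba},\qquad \ba=(n+1)(p-1)\sum\nolimits_{\tau\text{ final}}\be_\tau\in L .
\end{equation}

\subsection{The doubling map}
\begin{proposition}\label{double}
Let $\cV$ be a neutral line bundle over $R_m$ and let $H=H^i(\cV)$. There is a $\TT$-linear embedding
\[
H[U]/(U^2-T_\fp U+S_\fp)\hookrightarrow H^i(\cF_0\otimes\cV)^\ord ,
\]
where $U$ is an indeterminate on the left.
\end{proposition}

\begin{proof}
By Lemma \ref{E}(1) we may replace $\cF_0$ by $\cE_0$. We define maps between $\cO$-flat sheaves, and check identities between them in characteristic zero. Tensoring with $\cV$, on which $\phi$ is an isomorphism, then gives identities on cohomology.

In characteristic zero a section of $\omega\otimes\cE_0$ is a rule $f(A,C)\in\omega$, where $C$ runs over the lines in $A[\fp]$. Omitting pullbacks by isogenies from the notation,
\[
(Uf)(A,C)=q^{-1}\sum\nolimits_{C_1\neq C}f(A/C_1,A[\fp]/C_1).
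\]
The function $u$ equal to $q$ on all non-zero points of $A[\fp]$ is a section of $\cE_0$ over $\cO$, because $q-u$ is the trace form of the dual algebra. Define $\iota_1,\iota_2:H\to H^i(\cE_0\otimes\cV)$ by
\[
\iota_1(y)=y\otimes u,\qquad \iota_2(y)=\tr\big(\pi_2^*y\otimes(u-\phi u)\big).
\]
Then $U\iota_1=\iota_1T_\fp-\iota_2$ by definition. In characteristic zero, $(\iota_2y)(A,C)=y(A/C)$.

Evaluation at a non-zero point of $C$ maps $\pi_1^*\cE_0$ onto the ideal of $\cO_Y$ generated by the product of the Raynaud parameters of $C$. This is the Fitting ideal of $\omega_C=\operatorname{coker}(\omega_{A'}\to\omega_A)$, namely $(\prod_\tau\alpha_\tau)$. So evaluation is a surjection
\[
\mathrm{ev}:\pi_1^*(\omega\otimes\cE_0)\to\pi_2^*\omega\subset\pi_1^*\omega .
\]
The endomorphism $y\mapsto\mathrm{ev}(\tr(y\otimes(u-\phi u)))$ of the bundle $\pi_{1*}\pi_2^*\omega$ is the identity. Hence $\mathrm{ev}\circ\iota_2=\pi_2^*$ on cohomology.

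Let $w$ be the automorphism $(A\to A')\mapsto(A'\to A/A[\fp])$ of $Y$. On $\pi_2^*(\omega\otimes\cE_0)$ the map $\phi$ factors through $w^*\mathrm{ev}$. So $U\iota_2(y)$ is computed from the class $w^*\pi_2^*y$, which is $\pi_1^*S_\fp y$ up to a fixed isomorphism of line bundles. By the projection formula, $U\iota_2(y)$ is the image of $S_\fp y$ under a map of sheaves $\omega\to\omega\otimes\cE_0$. The formulas in characteristic zero identify this map with multiplication by $u$. Thus $U\iota_2=\iota_1S_\fp$.

Finally put $\chi=\tr\circ\,\mathrm{ev}$. Then $\chi\iota_1=q+1$ and $\chi\iota_2=T_\fp$, whence $\chi U\iota_1=qT_\fp$ and $\chi U\iota_2=(q+1)S_\fp$. The determinant $(q+1)^2S_\fp-qT_\fp^2$ is invertible on $H$, so $(\iota_1,\iota_2)$ is injective. The map $y+Uy'\mapsto\iota_1y+U\iota_1y'$ is therefore a $\TT$-linear embedding. Its image is ordinary because $S_\fp$ is invertible.
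\end{proof}

\section{Pseudo-representations and their ramification}

\subsection{Hecke modules of ordinary Galois type}
The following combines the modules of Galois type of \cite{ERX} with the ordinary determinants of \cite{CS}.

\begin{definition}
A finite $\TT$-module $M$ is of \emph{ordinary Galois type} if there is a continuous two-dimensional pseudo-representation of $G_F$, with trace $t$ and determinant $\delta$, as follows. It takes values in the algebra generated by the $T_\fq,S_\fq$ in $\operatorname{End}(M)$. For $\fq\notin\mathtt S\cup Q$ it is unramified at $\fq$, with $t(\Frob_\fq)=T_\fq$ and $\delta(\Frob_\fq)=S_\fq$. For all $h\in G_F$, all $\sigma$ in the inertia group $I_\fp$ and all Frobenius lifts $\gamma$ at $\fp$,
\begin{equation}\label{ordrel}
\delta(\sigma)=1,\qquad U^2-t(\gamma)U+\delta(\gamma)=0,\qquad t(h\sigma\gamma)-t(h\gamma)=U\big(t(h\sigma)-t(h)\big).
\end{equation}
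We use the same term for unions of such modules.
\end{definition}

By the density of Frobenius elements the pseudo-representation is unique. The class of these modules is stable under direct sums, subquotients and filtered colimits, though not under extensions.

\subsection{Vanishing in regular weights}
We work over $\FF$, at a fixed level. Let $Y_J\subset Y_\FF$ be defined by $\alpha_\tau=0$ for $\tau\in J$ and $\beta_\tau=0$ for $\tau\in J^c=\Sigma_\fp-J$. If $J\neq\emptyset,\Sigma_\fp$, then $Y_J$ avoids the ordinary locus and is proper. In that case let $P_J$ be the closed set obtained from $X_\FF$ by applying $d$ times the operation $W\mapsto\pi_2(Y_J\cap\pi_1^{-1}W)$. Define $P'_J$ in the same way with $\pi_1$ and $\pi_2$ exchanged. If $J=\emptyset$ or $\Sigma_\fp$, put $P_J=P'_J=X^*_\FF$.

\begin{lemma}\label{support}
Let $J\neq\emptyset,\Sigma_\fp$. There are closed subschemes $P,P'$ supported on $P_J,P'_J$ with the following property. For every Hecke bundle $\cW$ and $\cF=\lambda_J^\one\otimes\cW$, the group $H^i_c(\cF)^\ord$ injects into $H^i(P,\omega\otimes\cF)$, and $H^i(\cF)^\ord$ lies in the image of $\Ext^i(\cO_{P'},\omega\otimes\cF)$.
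\end{lemma}

\begin{proof}
On $\lambda_J^\one$ the map $\phi$ kills the ideal of $Y_J$, since $\alpha_\tau\beta_\tau=0$. Put $\cM=\pi_2^*(\omega\otimes\lambda_J^\one)|_{Y_J}$. Then $U$ is pullback to $H^i(Y_J,\cM\otimes\pi_1^*\cW)$, followed by the map induced by a morphism $\theta:R\pi_{1*}\cM\to\omega\otimes\lambda_J^\one$ which does not depend on $\cW$.

Let $W$ be a closed subscheme of $X_\FF$, and let $\mathcal I$ be the ideal of $\pi_1^{-1}W$. The complex $\pi_1^!((\omega\otimes\lambda_J^\one)|_W)$ is supported on $\pi_1^{-1}W$. So any morphism from $\cM$ to it vanishes on $\mathcal I^n\cM$ for large $n$, by Deligne's formula for cohomology on the complement. By adjunction, $\theta$ followed by restriction to $W$ vanishes on $R\pi_{1*}(\mathcal I^n\cM)$. Hence there is a thickening $W_1$ of $\pi_2(Y_J\cap\pi_1^{-1}W)$, independent of $\cW$, such that $U$ takes classes vanishing on $W_1$ to classes vanishing on $W$. Iterating, $U^d$ kills the classes that vanish on a fixed thickening $P$.

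Dually, suppose a class comes from $\Ext^i(\cO_W,\omega\otimes\cF)$. Its image under $U$ comes from the cohomology of $R\pi_{1*}(L\pi_2^*R\mathcal Hom(\cO_W,\cO)\otimes\cM)\otimes\cW$. The first factor is a bounded coherent complex supported on $\pi_1(Y_J\cap\pi_2^{-1}W)$. Its map to $\omega\otimes\lambda_J^\one$ therefore factors through $R\mathcal Hom(\cO_{W_1},\omega\otimes\lambda_J^\one)$ for some thickening $W_1$ of that set. Iterating gives $P'$.
\end{proof}

\begin{lemma}\label{positive}
After replacing $\cL$ by a power, there is $\bb\in L$ with $\bb\geq0$ such that
\[
H^i\big(X^*_\FF,\cG\otimes(\lambda_J^\bb\otimes\cL')^t\big)=0\qquad(i>|J|,\ t\gg0)
\]
for every coherent sheaf $\cG$ supported on $P_J$. The same holds for $P'_J$, with $J^c$ in place of $J$ in the formula.
\end{lemma}

\begin{proof}
For $J=\emptyset$ this is Serre's vanishing theorem, so assume $J\neq\emptyset$.

\emph{Step 1: lattices.} Lift the filtrations on $\omega_A$ to the Dieudonn\'e module of $A[\fp^\infty]$, and identify the isotypic parts of the isocrystal by Frobenius. A geometric point of $X_\FF$ then gives a chain $(M_i)_{i\in\ZZ}$ of lattices in a plane, each of colength one in the next. Identify $\Sigma_\fp$ with $\ZZ/d$. The quotients $M_i/M_{i-1}$ and $\varpi_\fp^{-1}M_{i-1}/M_i$ are Frobenius twists $\omega_i^{\mu_i}$ and $\eta_i^{\mu_i}$, where $\mu_i\in p^\ZZ$ and $\mu_{i-1}=n_i\mu_i$. The homothety classes $v_i$ of the $M_i$ form a path in the Bruhat--Tits tree. A point of $Y_\FF$ gives a second chain $M'_i\subset M_i$, of colength one. Here $\alpha_i=0$ means $M'_i=M_{i-1}$, and $\beta_i=0$ means $M'_{i-1}=\varpi_\fp M_i$.

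Choose $\hgt:\ZZ\to\ZZ$ such that the step $\hgt(i)-\hgt(i-1)$ is $-1$ for $i\in J$ and $+1$ otherwise. On $Y_J$, the value of $v'$ at the lower end of any step equals the value of $v$ at its upper end. Call $[a,b]$ an \emph{excursion} if $\hgt(a)=\hgt(b)$ is the minimum of $\hgt$ on $[a,b]$. If the minimum is attained only at the ends, then $v'_a=v_{a+1}$ and $v'_b=v_{b-1}$, and $[a+1,b-1]$ is an excursion of smaller amplitude. Amplitudes are at most $d$. By induction,
\begin{equation}\label{fold}
\text{on $P_J$, we have $v_a=v_b$ for every excursion $[a,b]$.}
\end{equation}
The same holds on $P'_J$ for $-\hgt$, that is, for $J^c$. So it suffices to treat $P_J$.

Let $x_i=\mu_ic_1(\omega_i)$ in the rational Chow ring of $X_\FF$. Computing $c_2(\cH_i)$ from the two sequences \eqref{hodge} gives $x_i^2=x_{i-1}^2$. As $x_{i-d}=qx_i$, we get $x_i^2=0$. Likewise $c_1(\omega_\tau)^2=0$ for $\tau\in\Sigma'$. Match an upward step $i$ with the first later step $i'$ that returns to height $\hgt(i-1)$, if there is one. By \eqref{fold}, $x_i+x_{i'}=0$ on $P_J$.

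\emph{Step 2: the case $|J|<d/2$.} Now $\hgt(i)\to\pm\infty$ as $i\to\pm\infty$. Let $\ell(a)$ be the last index of height $a$. The unmatched steps are exactly the steps $\ell(a)+1$. By \eqref{fold}, $v_{\ell(a)+1}=v_{\ell(a+1)}$ on $P_J$. So the lattices
\[
M''_i=\varpi_\fp^{(\ell-i)/2}M_\ell,\qquad \ell=\ell(\hgt(i)),
\]
again form a periodic chain, with the same determinants as the $M_i$. By Dieudonn\'e theory over perfect rings (\cite{Lau}), they define a polarized abelian scheme with filtration, quasi-isogenous to $A$. We obtain a morphism $\Psi$ from the perfection of $P_J$ to that of $X_\FF$. It descends to $P_J$ after composition with a power of Frobenius.

If the step $i$ joins the heights $a$ and $a+1$, then $\Psi^*x_i=\pm x_{\ell(a)+1}$, with the sign of the step. Also $\Psi^*\omega_\tau=\omega_\tau$ for $\tau\in\Sigma'$. Up to a positive factor, the coefficient of $x_{\ell(a)+1}$ in $\Psi^*\cL_\fp$ is the sum of $\pm c_i/\mu_i$ over these steps. The signs alternate, starting and ending with $+$, and $c_i/\mu_i$ increases with $i$. So the coefficient is positive. After passing to a power, $\Psi^*\cL\simeq\lambda_J^\bb\otimes\cL'$ with $\bb\geq0$ in $L$.

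On a fiber of $\Psi$, the unmatched classes and those indexed by $\Sigma'$ vanish. The ample class is there a combination of $|J|$ classes of square zero, so the fiber has dimension at most $|J|$. The Leray spectral sequence and Serre's theorem give the assertion.

\emph{Step 3: the case $|J|\geq d/2$.} All upward steps are matched, so the same numerical argument gives $\dim P_J\leq g-d+|J|$. We take $\bb=0$. By the Serre--Tate theorem, each complete local ring of $X_\FF$ is a power series ring in $g-d$ variables over the deformation ring of the filtered group $A[\fp^\infty]$. Call a closed set \emph{saturated} if it is $X^*_\FF$, or if it avoids the cusps and is formally pulled back from that deformation ring at each point. Working on one component of $X^*_\FF$ at a time, $P_J$ is saturated. Irreducible components of saturated sets, and their intersections with $Z_\tau$ for $\tau\in\Sigma_\fp$, are saturated. A non-empty saturated set has dimension at least $g-d$.

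We show by induction on $k$ that if $\cG$ is supported on a saturated set $W$ of dimension at most $g-d+k$, then there is $t_0$ with
\[
H^i(\cG\otimes\cL^t\otimes\cL_\fp^{-n})=0\qquad(i>k,\ t\geq t_0,\ n\geq0).
\]
We may assume that $W$ is integral and that $\cG$ is an $\cO_W$-module. As in \eqref{period}, $\cL_\fp|_W$ is a combination of those divisors $Z_\tau$, $\tau\in\Sigma_\fp$, which do not contain $W$. So $\cG$ and $\cG\otimes\cL_\fp^{-1}$ are linked by a finite chain of multiplications by the corresponding $h_\tau$. The kernels and cokernels are supported on saturated sets of smaller dimension, and vanish if $k=0$. By induction, for $i>k$ and $t\gg0$ the group is independent of $n$. It vanishes for $n=0$ by Serre's theorem. Taking $n=t$ finishes the proof.
\end{proof}

\begin{proposition}\label{vanish}
Let $\lambda=\lambda_J^\ba$ be regular, and put $r=|J|$. For every neutral bundle $\cV$ and every stratum $Z$ over $\FF$:
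\begin{enumerate}
\item[(a)] $H^i(\lambda\otimes\cV\otimes\cO_Z)^\ord=0$ for $i<r$;
\item[(b)] $H^i_c(\lambda\otimes\cV\otimes\cL'^{\,t}\otimes\cO_Z)^\ord=0$ for $i>r$ and $t\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (b), the Koszul resolution reduces us to $Z=X_\FF$. By Lemma \ref{move}(2) we may replace $\ba$ by $\ba+t\bb$. Now apply Lemmas \ref{support} and \ref{positive}, or Lemmas \ref{cusp} and \ref{positive} if $J=\emptyset$ or $\Sigma_\fp$.

For (a), replace $\ba$ by $\ba+t\bb'$, where $\bb'$ is the vector attached to $P'_J$. We may assume that the inverse of $\lambda_J^{\bb'}$ is $\lambda_{J^c}^{\bb'}$. The same lemmas and Serre duality on $X^\tor_\FF$ show that $H^i(\lambda\otimes\cV\otimes\cL'^{\,-t})^\ord=0$ when $g-i>d-r$ and $t\gg0$. The Koszul resolution of $\cO_{Z_I}$ has length at most $g-d$, so
\begin{equation}\label{neg}
H^i(\lambda\otimes\cV\otimes\cL'^{\,-t}\otimes\cO_{Z_I})^\ord=0\qquad(i<r,\ t\gg0).
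\end{equation}
We now show, by descending induction on $I$ and for all $\cV$, that $H^i(\lambda\otimes\cV\otimes\cO_{Z_I^\circ})^\ord=0$ for $i<r$. The Cousin resolution of $\cO_{Z_I}$ in the variables $\Sigma'-I$ begins with $\cO_{Z_I^\circ}$. Its other terms are unions of iterated extensions of neutral twists of $\cO_{Z_{I'}^\circ}$, with $I'\supsetneq I$. By induction, the group in \eqref{neg} surjects onto the analogous group for $Z_I^\circ$. Since $\cL'$ is trivial on $Z_I^\circ$ by \eqref{period}, the claim follows. The Cousin resolution of $\cO_Z$ then gives (a).
\end{proof}

\subsection{Favorable weights}
Let a subscript $*$ denote either the ordinary part, or localization at a maximal ideal of $\TT$ not containing $U$. Adapting the terminology of \cite{ERX}, we call $\lambda=\lambda_J^{N\one}$ \emph{favorable in degree $r$} for $*$ if (a) and (b) of Proposition \ref{vanish} hold for the $*$-parts at all levels. They then hold over every $R_m$, by d\'evissage.

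\begin{proposition}\label{lift}
Let $\lambda=\lambda_J^{N\one}$ be favorable in degree $r$. Suppose that $N\geq m$, and that the $N$th power of the cyclotomic character is trivial modulo $\varpi^m$ on $I_\fp$. Let $\cV$ be a neutral bundle and $Z$ a stratum over $R_m$. At every small enough level and for $t\gg0$, the image of
\[
H^r_c(\lambda\otimes\cV\otimes\cL'^{\,t}\otimes\cO_Z)_*\to H^r(\lambda\otimes\cV\otimes\cL'^{\,t}\otimes\cO_Z)_*
\]
is of ordinary Galois type. If $\Sigma'=\emptyset$ and $r=0$, so is the whole target.
\end{proposition}

\begin{proof}
Put $\omega'=\bigotimes_{\tau\in\Sigma'}\omega_\tau$. Since $\cV\otimes\omega'^{\,-N}$ is neutral, $\cV$ is a quotient of a neutral sub-bundle $\cV_1$ of $\cV_2=\omega'^{\,N}\otimes\cB\otimes R_m$, for some $\cB$. By (b), $\cV_1\to\cV$ induces a surjection on the sources. By (a), $\cV_1\to\cV_2$ induces an injection on the targets. So we may assume $\cV=\cV_2$.

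Consider $\cW=\lambda\otimes\omega'^{\,N}\otimes\cL'^{\,t}\otimes\cB$ over $\cO$. The bundle $\omega\otimes\cW$ is the tensor product of $\cB$ with a line bundle for which $k_\tau+2l_\tau=N+1$ for all $\tau$. Hence it exists over $\cO$ at every small enough level. By (b), the Koszul resolution and Nakayama's lemma, $H^r_c(\cW)_*$ surjects onto the source. By (a), $H^r(\cW)_*$ is torsion-free. The module in question is therefore a quotient of the torsion-free module $M=\operatorname{im}(H^r_c(\cW)_*\to H^r(\cW)_*)$. For the last assertion we take $M=H^0(\cW)_*$ instead. In that case the weight is parallel and $\Gamma$ acts trivially on $V_0$, so that constant terms lift by Lemma \ref{cusp}, and sections lift by (b).

In characteristic zero, $\cB$ is trivialized by adding level at the primes above $p$ other than $\fp$. Thus $M[1/p]$ lies in a sum of interior coherent cohomology groups of cohomological weight and of level prime to $\fp$, or in a space of holomorphic forms. Interior classes are represented by square-integrable automorphic forms (\cite{Har}). So the image $\TT_M$ of $\TT$ in $\operatorname{End}(M)$ is reduced, and its characters come from regular cuspidal eigenforms or from pairs of Hecke characters. Each has a Galois representation $\rho$, which is crystalline at $\fp$ with Hodge--Tate weights $\{0,N\}$, and whose crystalline Frobenius has trace $U$ (\cite{Ski}). Since $U$ is a unit,
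\[
\rho|_{G_{F_\fp}}\simeq\begin{pmatrix}\psi_1&\ast\\0&\psi_2\end{pmatrix}.
\]
Here $\psi_2$ is unramified, $\psi_1|_{I_\fp}$ is the $N$th power of the cyclotomic character $\varepsilon$, and $\psi_2(\gamma)$ is the unit root of $x^2-Ux+q^N\varepsilon(\gamma)^{-N}\det\rho(\gamma)$.

These representations give a pseudo-representation with values in the subalgebra of $\TT_M$ generated by the $T_\fq,S_\fq$. By Hensel's lemma the unit roots give an element $U_0\in\TT_M$, congruent to $U$ modulo $q^N$. We have $(\rho(\sigma)-\varepsilon(\sigma)^N)(\rho(\gamma)-U_0)=0$ for each $\rho$. Multiplying by $\rho(h)$, taking traces and reducing modulo $\varpi^m$ gives the third relation of \eqref{ordrel}. The first two follow in the same way from the triangular shape.
\end{proof}

The following observation deals with the remaining non-cuspidal sections. Let $\tau\in\Sigma'$ and let $\cF$ be a Hecke bundle over $R_m$. Since $Z_\tau$ meets every component and $H^0(\cF)$ is finite,
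\begin{equation}\label{restrict}
H^0(\cF)\hookrightarrow H^0(\cF\otimes\cO_Z)\quad\text{for a large enough thickening $Z$ of $Z_\tau$.}
\end{equation}

\begin{corollary}\label{cousin}
Suppose that $p$ is unramified in $F$. Let $\cV$ be neutral and let $I\subset\Sigma'$.
\begin{enumerate}
\item If $\lambda_J^\ba$ is regular, then $\HH^i(\lambda_J^\ba\otimes\cV\otimes\cC_I)^\ord=0$ for $i\neq|J|$.
\item If $N$ is a positive multiple of $(p-1)p^m$, then over $R_m$ the module $\HH^{|J|}(\lambda_J^{N\one}\otimes\cV\otimes\cC_I)^\ord$ is of ordinary Galois type.
\end{enumerate}
\end{corollary}

\begin{proof}
The sheaf $\cV\otimes\cC_I$ is a union of sheaves $\cV'\otimes\cO_Z$ with $\cV'$ neutral. So Proposition \ref{vanish}(a) gives the vanishing for $i<|J|$. The coefficients in \eqref{period} are non-negative, so a power of $\cL'$ has an invariant section on $Z$ which is invertible on $Z_I^\circ$. Hence $\cV'\otimes\cO_Z\to\cV\otimes\cC_I$ factors through $\cV'\otimes\cL'^{\,t}\otimes\cO_Z$ for arbitrarily large $t$. By \eqref{fromc}, every class comes from $H_c^i$ at some level, unless $i=0$ and $I=\emptyset$. For such classes we conclude by Propositions \ref{vanish}(b) and \ref{lift}. If $i=0$ and $I=\emptyset$, use the last assertion of Proposition \ref{lift} when $\Sigma'=\emptyset$. When $\Sigma'\neq\emptyset$, \eqref{restrict} reduces us to the case $I=\{\tau\}$.
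\end{proof}

Without the positivity in \eqref{period} we can still control eigenvalues. Call a maximal ideal $\fm$ of $\TT$ with finite residue field \emph{extraneous} if $U\notin\fm$ and $\TT/\fm$ is not of ordinary Galois type. Modules of ordinary Galois type vanish after localization at such an ideal.

\begin{corollary}\label{extraneous}
Let $p$ be arbitrary. Suppose that $\lambda=\lambda_J^{N\one}$, with $N\geq1$ and $N\one\in L$, is favorable in some degree at an extraneous ideal $\fm$. Then $H^\bullet(\lambda\otimes\cV\otimes\cO_Z)_\fm=0$ for all neutral $\cV$ and all strata $Z$ over $\FF$.
\end{corollary}

\begin{proof}
We may take $Z=Z_I$. We use descending induction on $I$, for all $\cV$ and all levels at once. By the inductive hypothesis, multiplication by $h_\tau$ for $\tau\in\Sigma'-I$ is an isomorphism on the localizations of $H^\bullet$ and $H_c^\bullet$. By \eqref{period}, these are unchanged on twisting by $\cL'$. Hence (a), (b) and Proposition \ref{lift} show that $H^i_c\to H^i$ is zero at $\fm$, in every degree and at every small enough level. By \eqref{fromc}, $\HH^i$ vanishes at $\fm$, except possibly if $i=0$ and $I=\emptyset$. That case follows from \eqref{restrict} if $\Sigma'\neq\emptyset$, and otherwise from (a) or the last assertion of Proposition \ref{lift}. We conclude by \eqref{amitsur}.
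\end{proof}

\subsection{Existence of pseudo-representations}
\begin{proof}[Proof of Theorem \ref{A}]
The previous paragraph remains valid when no prime $\fp$ is singled out. One takes $\Sigma'=\Sigma$, $U=1$, $\lambda=\cO$ and $N=r=0$, and omits \eqref{ordrel} together with the conditions on $N$. Condition (a) is then empty, and (b) is Serre's theorem combined with Lemma \ref{cusp}. For every weight $\kappa$, the bundle $\cV=\omega^\kappa\otimes\omega^{-1}$ is now neutral.

Let $\cD^\bullet$ be the total complex of $\cV\otimes\cC^\bullet\otimes\cO_\infty^{\otimes(\bullet+1)}$, which resolves $\cV$. If $p$ is unramified, Corollary \ref{cousin} shows that $H^i(\cV)$ is a subquotient of $H^0(\cD^i)$, and that the latter carries a pseudo-representation. For arbitrary $p$, Corollary \ref{extraneous} gives the assertion on eigenclasses.

So far we have no information at the primes of $Q$. The construction of $Q$ also yields two disjoint sets $Q,Q'$ such that the Frobenius elements outside their union are dense. The two resulting pseudo-representations agree, which gives the required properties at every $\fq\notin\mathtt S$.
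\end{proof}

\subsection{Unramifiedness for odd unramified primes}
Assume that $p$ is odd and unramified, and that $\omega^\kappa=\omega\otimes\cV$ is one at $\fp$. Let $(\cD^\bullet,\partial)$ be the total complex of $\cV\otimes\cC^\bullet\otimes\cO_\infty^{\otimes(\bullet+1)}$, now formed with $\Sigma'=\Sigma-\Sigma_\fp$. Its terms are flat over $R_m$. We rescale its differential, setting
\[
\cK_n^\bullet=(\cF_n\otimes\cD^\bullet,\ p^n\partial).
\]
Thus $H^i(\cK_0^\bullet)=H^i(\cF_0\otimes\cV)$.

\begin{proposition}\label{key}
For all $i$ and $n$, the $\TT$-module $H^i(\cK_n^\bullet)^\ord$ is a subquotient of $H^i(\cK_{n+1}^\bullet)^\ord$.
\end{proposition}

\begin{proof}
Let $\cF^+\subset\cF_n$ be obtained by replacing one factor $\cE_\tau$ by $\cE'_\tau$, for each $\tau\in\Sigma_\fp$. By Lemma \ref{E}(3) there is an equivalence $\cF_{n+1}\to\cF^+$. For $a\in\ZZ$ put
\[
\cG^a=\cF_n\cap p^{a-d}\cF^+ .
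\]
Locally we can split $\cE_\tau=E_\tau\oplus E_\tau^\dagger$ so that $\cE'_\tau=pE_\tau\oplus E^\dagger_\tau$. Then $\cF_n=\bigoplus_JE_J$, where $E_J$ involves $E^\dagger_\tau$ exactly for $\tau\in J$, and
\[
\cG^a=\bigoplus\nolimits_Jp^{\max(0,\,a-|J|)}E_J .
\]
So $\cG^a$ is a Hecke bundle. It equals $\cF_n$ for $a\leq0$, and $p^{a-d}\cF^+$ for $a\geq d$. The quotient $\mathrm{gr}^t=\cG^t/(\cG^{t+1}+p\cG^{t-1})$ is a bundle over $\cO/p$, whose reduction modulo $\varpi$ is $\bigoplus_{|J|=t}\cQ_J$. Since $p$ is odd, the monomials in \eqref{QJ} are regular. By Corollary \ref{cousin}(1), the ordinary cohomology of $\mathrm{gr}^t\otimes\cD^k$ is concentrated in degree $t$.

The local description shows that $\cG^b/\cG^{b+1}$ is filtered by the images of the $p^{b-t}\cG^t$ with $t\leq b$, with graded pieces $\mathrm{gr}^t$. Similarly $\cG^{b+1}/p\cG^b$ is filtered by the images of the $\cG^t$ with $t>b$, with graded pieces $\mathrm{gr}^t$. Therefore:
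\begin{itemize}
\item $\cG^a\subset\cF_n$ is a composite of inclusions of lattices with quotients $\mathrm{gr}^t$, $t<a$;
\item $\cG^a\subset p^{a-d}\cF^+$ is a composite of inclusions of lattices with quotients $\mathrm{gr}^t$, $t>a$.
\end{itemize}
Tensor one such inclusion with $\cD^k$. As $\cD^k$ is flat over $R_m$, the kernel and cokernel are both isomorphic to $\mathrm{gr}^t\otimes\cD^k$. So the cone has ordinary cohomology only in degrees $t-1$ and $t$.

Now form the complexes
\[
\cM^k=\cG^{i-k}\otimes\cD^k,\qquad \mathcal N^k=p^{i-k-d}\cF^+\otimes\cD^k ,
\]
whose differentials are the inclusions of lattices tensored with $p^n\partial$. There are morphisms $\cK_n^\bullet\leftarrow\cM^\bullet\to\mathcal N^\bullet$. Rescaling the terms identifies $\mathcal N^\bullet$ with $(\cF^+\otimes\cD^\bullet,p^{n+1}\partial)$, which has the same ordinary cohomology as $\cK_{n+1}^\bullet$.

For $\cM^\bullet\to\cK_n^\bullet$, the $k$th column involves only $t<i-k$. So the cone has ordinary cohomology in degrees $\leq i-1$, and $H^i(\cM^\bullet)^\ord\to H^i(\cK_n^\bullet)^\ord$ is surjective. For $\cM^\bullet\to\mathcal N^\bullet$, the $k$th column involves only $t>i-k$. So the cone has ordinary cohomology in degrees $\geq i$, and $H^i(\cM^\bullet)^\ord\to H^i(\mathcal N^\bullet)^\ord$ is injective.
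\end{proof}

\begin{lemma}\label{deep}
If $n+1=2p^m$, then $H^i(\cK_n^\bullet)^\ord$ is of ordinary Galois type.
\end{lemma}

\begin{proof}
The differential $p^n\partial$ is zero, so it suffices to treat each $\HH^r(\cF_n\otimes\cV\otimes\cC_I)^\ord$. Put $N=(p-1)p^m$, so that $\cF_n=\bigotimes\cE_\tau^{\otimes2N}$. Let $\Gamma^N\cE_\tau\subset\cE_\tau^{\otimes N}$ be the bundle of symmetric tensors. By Lemma \ref{equiv}(2) we may replace $\cF_n$ by $\bigotimes_\tau(\Gamma^N\cE_\tau\otimes\cE_\tau^{\otimes N})$.

Lift the maps of Lemma \ref{E}(2) locally to $R_m$. Since $p^m\mid N$, their $N$th powers do not depend on the lifts. They glue to morphisms of Hecke bundles over $R_m$, namely a surjection $\Gamma^N\cE_\tau\to\omega_\tau^N$ and the inclusion of a sub-bundle $\eta_\tau^N\to\Sym^N\cE_\tau$. Let $\cE_\tau^\circ$ be the kernel of the first. Modulo $\varpi$ it contains $\eta_\tau^{\otimes N}$. So at a generic point of $Y_\FF$, the rank of $\phi$ on $\cE_\tau^\circ$ is $1$ if $\beta_\tau\neq0$, and $0$ if $\alpha_\tau\neq0$. By Lemma \ref{equiv}(2), all of the following maps are equivalences (we omit the index $\tau$):
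\begin{gather*}
\omega^N\otimes\cE^{\otimes N}\leftarrow\omega^N\otimes\Gamma^N\cE\to\omega^{2N},\\
\cE^\circ\otimes\cE^{\otimes N}\to\cE^\circ\otimes\Sym^N\cE\leftarrow\cE^\circ\otimes\eta^N\to\cE^{\otimes N}\otimes\eta^N\to\Sym^N\cE\otimes\eta^N\leftarrow\eta^{2N}.
\end{gather*}
The $\cE_\tau^\circ$ thus define a product filtration whose $t$th graded piece is equivalent to $\bigoplus_{|J|=t}\lambda_J^{2N\one}$. By Corollary \ref{cousin}(1), that piece contributes only in degree $t$. So the ordinary part of $\HH^r$ is a subquotient of that of the $r$th graded piece, and Corollary \ref{cousin}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{key} and Lemma \ref{deep}, $H^i(\cF_0\otimes\cV)^\ord$ is of ordinary Galois type. By Proposition \ref{double}, so is
\[
H[U]/(U^2-T_\fp U+S_\fp)=H\oplus UH .
\]
Its pseudo-representation is that of Theorem \ref{A}, and its values preserve both summands. Apply \eqref{ordrel} to elements of the first summand and compare components. The third relation gives $t(h\sigma)=t(h)$ for all $h\in G_F$ and $\sigma\in I_\fp$. Together with $\delta(\sigma)=1$, this says that the pseudo-representation is unramified at $\fp$. The second relation reads $(T_\fp-t(\gamma))U+(\delta(\gamma)-S_\fp)=0$. It gives $t(\gamma)=T_\fp$ and $\delta(\gamma)=S_\fp$.
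\end{proof}

\subsection{Arbitrary primes}
We drop the assumptions on $p$ and work over $\FF$.

\begin{lemma}\label{all}
Let $\fm$ be extraneous and let $\cV$ be a neutral line bundle. Then $H^\bullet(\lambda_J^\ba\otimes\cV)_\fm=0$ for every $J$ and every non-zero $\ba\geq0$ in $L$.
\end{lemma}

\begin{proof}
Suppose first that $\ba$ is regular. By Lemma \ref{move}(2) we may take $\ba=2(q-1)\one$. Proposition \ref{vanish} and Corollary \ref{extraneous} give the vanishing, even for all neutral bundles and on all strata.

Suppose next that $\ba=\one$. Let $\tau\notin J$. The bundle $\cH_\tau\otimes\lambda_J^{\one-\be_\tau}$ is an extension of $\lambda^\one_{J\cup\{\tau\}}$ by $\lambda^\one_J$. Apply the second sequence of \eqref{hodge} to it, and use Lemma \ref{move}(1) to move the $n_\tau$ new factors from $\tau-1$ around the cycle to $\tau$. Up to equivalences and extensions, the bundle is thereby built from monomials with the regular exponent $\one+(q-1)\be_\tau\in L$. By the first case it has no cohomology at $\fm$. Using the long exact sequences for one $\tau$ at a time, we find
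\[
H^i(\lambda_J^\one\otimes\cV'\otimes\cO_Z)_\fm\simeq H^{i+|J|}(\lambda_\emptyset^\one\otimes\cV'\otimes\cO_Z)_\fm
\]
for all $i\in\ZZ$, all neutral $\cV'$ and all strata $Z$. Taking $J=\Sigma_\fp$ shows that $\lambda_\emptyset^\one$ satisfies (a) at $\fm$ with $r=d$. It satisfies (b) with $r=d$ by the case $J=\Sigma_\fp$ of Lemma \ref{positive}, where $P_J=X^*_\FF$ and $\bb=0$. So Corollary \ref{extraneous} gives the vanishing for $J=\emptyset$, and hence for all $J$.

Suppose finally that some $a_\tau$ is zero, and argue by induction on the number of zero entries. If some entry is at least $2$, Lemma \ref{move}(1) moves a factor from it along the cycle until it reaches a zero entry. This lowers the number of zeros. If all entries are at most $1$, then $e_\fp\geq2$, because for $e_\fp=1$ the only such vectors that can lie in $L$ are $0$ and $\one$. Lemma \ref{bwb} then lets us move single factors to adjacent empty positions, without changing the number of zeros. After finitely many moves some factor crosses a step with $n_\tau=p$, which creates an entry at least $2$.
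\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Enlarge $\FF$ so that $x^2-ax+s=(x-\alpha)(x-\beta)$. By Proposition \ref{double}, $(U-\beta)c$ is a non-zero eigenvector in $H^i(\cF_0\otimes\cV)$. It has $U$-eigenvalue $\alpha\neq0$ and the same tame eigenvalues as $c$. By \eqref{QJ} and Lemma \ref{all}, its maximal ideal is not extraneous. So the trace and determinant of $\bar\rho_c$ satisfy \eqref{ordrel} with $U=\alpha$, and by symmetry with $U=\beta$.

If $\alpha\neq\beta$, subtracting the two instances of the third relation gives $t(h\sigma)=t(h)$ for all $h$ and $\sigma$. Since $\delta(\sigma)=1$ and $\bar\rho_c$ is semisimple, $\bar\rho_c$ is unramified at $\fp$. By the second relation, $\bar\rho_c(\Frob_\fp)$ has eigenvalues $\alpha$ and $\beta$.

It remains to prove unipotence in general. Suppose that $\bar\rho_c$ is not a sum of two equal characters. Then the trace form is non-degenerate on the algebra spanned by its image, so $(\bar\rho_c(\sigma)-1)(\bar\rho_c(\gamma)-\alpha)=0$ for all $\sigma$ and $\gamma$. If $\bar\rho_c(\gamma)=\alpha$ for every Frobenius lift $\gamma$, then $\bar\rho_c$ is unramified. Otherwise inertia fixes a non-zero vector, and it is unipotent because $\delta(\sigma)=1$. If instead $\bar\rho_c=\chi\oplus\chi$, the second relation gives $\chi(\gamma)=\alpha$ for every Frobenius lift, so $\chi$ is unramified.
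\end{proof}

\end{document}
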